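\documentclass[12pt,a4paper]{amsart}
\usepackage[top=35mm, bottom=35mm, left=30mm, right=30mm]{geometry}
\usepackage{amssymb}
\usepackage{mathptmx}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}
\newtheorem*{ques}{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\bq}{\mathbf{q}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title[Periodic points of expansive homeomorphisms]{The existence of periodic points for expansive homeomorphisms of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $f$ is an expansive homeomorphism of an infinite, locally contractible, compact metric space. We prove that some power of $f$ has a subsystem conjugate to the full shift on two symbols. In particular, every expansive homeomorphism of a compact manifold has a periodic point, which answers a question stated by Potrie. An example shows that local contractibility cannot be replaced by path connectedness.
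\end{abstract}

\maketitle

\section{Introduction}

In this paper a {\it system} $(X,f)$ consists of a nonempty compact metric space $(X,d)$ and a homeomorphism $f$ of $X$. It is {\it expansive} if there is a positive constant which $\sup_{n\in\mathbb Z}d(f^nx,f^ny)$ exceeds whenever $x\neq y$. The basic examples behave very differently with respect to periodic points. Anosov and pseudo-Anosov maps have infinitely many of them, while a subshift may have none. Ma\~n\'e proved that a minimal expansive system is zero-dimensional (see \cite{Mane}), and Shi, Xu and Yu obtained the same conclusion when every point is recurrent (see \cite{SXY}). So the topology of $X$ can force an expansive homeomorphism to have orbits of a special kind. The following open question is stated in Potrie's survey \cite{Po} of the work of Lewowicz.

\begin{ques}
Does every expansive homeomorphism of a compact manifold have a periodic point?
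\end{ques}

Positive answers have been obtained under additional hypotheses. The pseudo orbit tracing property is sufficient (see \cite{AH}). Ma\~n\'e showed that $C^1$-robustly expansive diffeomorphisms satisfy Axiom A (see \cite{Mane75}). Vieitez used Pesin theory to show that an expansive $C^{1+\theta}$ diffeomorphism of a closed $3$-manifold without wandering points is conjugate to a linear Anosov map (see \cite{Vi}). In the higher dimensional theory of Artigue, Brum and Potrie, a dense set of topologically hyperbolic periodic points is part of the hypotheses (see \cite{ABP}). In dimension two, the question is settled by the classification due to Hiraide and Lewowicz.

\begin{thm}[\cite{Hi,Le}]\label{surface}
An expansive homeomorphism of a closed connected surface is conjugate to an Anosov or a pseudo-Anosov map. In particular, it has infinitely many periodic points.
\end{thm}

Our aim is to prove the last assertion of Theorem \ref{surface} in all dimensions, with no further condition on $f$. A space is {\it locally contractible} if every neighborhood $U$ of a point contains a neighborhood of that point which is contractible in $U$. Topological manifolds, polyhedra and absolute neighborhood retracts have this property.
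\medskip

Our main result is as follows.

\begin{thm}\label{mainthm}
Let $f$ be an expansive homeomorphism of an infinite, locally contractible, compact metric space $X$. Then there are $N\geq1$ and a compact set $\Lambda=f^N(\Lambda)\subset X$ such that $(\Lambda,f^N)$ is topologically conjugate to the full shift on $\{0,1\}^{\mathbb Z}$.
\end{thm}

Let us comment on the proof. Shi, Xu and Yu, refining an argument of Ma\~n\'e, use a hyperbolic metric to stretch a stable continuum, cut out a piece lying in a chosen ball, and repeat. The nested pieces determine an orbit with the chosen itinerary, in their case one that avoids a ball. We also use a hyperbolic metric, but we want the itinerary to be periodic, and we follow cohomology classes through a similar stretching and cutting. Each step becomes a linear map, and local contractibility makes its rank finite. An itinerary along which some class survives can then be closed up by linear algebra.

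Linear maps of this kind are known in Conley index theory (see \cite{Sz,Gi}). The closest earlier work is that of Richeson and Wiseman \cite{RW}, who attach such maps to expansive systems and obtain orbits from their nonzero products. The shifts defined by nonzero products, and their periodic points, were studied by Kwapisz \cite{Kw}. The difficulty that remains is that all long products might be zero. Even on manifolds, nearby local stable and unstable sets need not meet (see \cite{FR}), and local stable sets need not be locally connected (see \cite{Ar}).

The next theorem removes this difficulty and is the main new ingredient. We give each stable set $W^s(x)$ the metric $\sup_{n\geq0}d(f^ny,f^nz)$, and call it {\it essential} if its cohomology with compact supports and coefficients in $\mathbb Z/2\mathbb Z$ is nonzero in some degree.

\begin{thm}\label{essential}
Let $(X,f)$ be an expansive system in which no stable set has a nonempty compact open subset. Then uncountably many stable sets are essential.
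\end{thm}

Theorem \ref{mainthm} answers the question at once, in a stronger form.

\begin{cor}\label{growth}
Let $f$ be an expansive homeomorphism of a compact topological manifold of positive dimension, with or without boundary. Then $f$ has periodic points, and
\[\limsup_{n\to\infty}\frac1n\log\#\{x: f^nx=x\}>0.\]
\end{cor}

We do not prove that the periodic points of a transitive expansive homeomorphism of a manifold are always dense. The method does give the following criterion.

\begin{cor}\label{omega}
Let $(X,f)$ be expansive with $X$ locally contractible. If $W^s(x)$ is essential, for instance if it is a manifold without boundary, then the $\omega$-limit set of $x$ lies in the closure of the set of periodic points.
\end{cor}

\section{Preliminaries}

This section collects the facts on expansivity and cohomology that the proofs rely on.

\subsection{Hyperbolic metrics and stable sets}

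For a system $(X,f)$, put
\[d_+(x,y)=\sup_{n\geq0}d(f^nx,f^ny).\]
This is a metric on $X$, and its topology does not depend on the compatible metric $d$. Set
\[W^s_r(x)=\{y: d_+(x,y)\leq r\},\qquad W^s(x)=\{y:\lim_{n\to\infty}d(f^nx,f^ny)=0\}.\]
The {\it stable sets} $W^s(x)$ form a partition of $X$. They will always carry the topology of $d_+$.

\begin{thm}[{\cite[Theorem 5.1]{Fa}}]\label{fathi}
If $(X,f)$ is expansive, then there are a compatible metric $d$ and constants $\lambda>1$, $\varepsilon>0$ such that for all $x,y\in X$,
\begin{equation}\label{hyp}
\max\{d(fx,fy),d(f^{-1}x,f^{-1}y)\}\geq\min\{\lambda d(x,y),\varepsilon\}.
\end{equation}
\end{thm}

The following consequences are standard.

\begin{prop}\label{basic}
Suppose that \eqref{hyp} holds.
\begin{itemize}
\item[(i)] If $s=\max_{|i|\leq n}d(f^ix,f^iy)<\varepsilon$, then $d(x,y)\leq\lambda^{-n}s$. In particular, $d_+(x,y)<\varepsilon$ implies $d_+(f^nx,f^ny)\leq\lambda^{-n}d_+(x,y)$ for $n\geq 0$.
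\item[(ii)] The map $f$ is a homeomorphism of $(X,d_+)$. If $f^m(B)$ has $d_+$-diameter less than $\varepsilon$ for some $m$, then $d$ and $d_+$ induce the same topology on $B$.
\item[(iii)] Each $W^s(x)$ is locally compact and is open in $(X,d_+)$. Moreover, $d_+(f^nx,f^ny)\to0$ uniformly for $y$ in any compact subset of $W^s(x)$.
\item[(iv)] There are at most countably many periodic points.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{hyp}, the maximum over $|i|\leq n-1$ is at most $s/\lambda$, and (i) follows by induction. The first part of (ii) follows from $d_+(x,y)=\max\{d(x,y),d_+(fx,fy)\}$. For the second part we may thus take $m=0$, and then (i) gives $d_+(x,y)\leq\max_{0\leq i<n}d(f^ix,f^iy)+\lambda^{-n}\varepsilon$ on $B$ for every $n\geq1$. By (i) and (ii), the ball $W^s_{\varepsilon/3}(y)$ is $d_+$-compact and lies in $W^s(y)$. Together with Dini's theorem this gives (iii). Finally, by (i), two distinct fixed points of $f^n$ are at least $\varepsilon$ apart at some time in $[0,n)$, so there are finitely many of them.
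\end{proof}

\subsection{Expansivity and the topology of the phase space}

We need two known theorems. The first is due to Ma\~n\'e.

\begin{thm}[\cite{Mane}]\label{dim}
If $(X,f)$ is expansive, then $X$ has finite covering dimension.
\end{thm}

The second goes back to Hiraide and Lewowicz \cite{Hi,Le}; see \cite[Theorem 0.1]{RH} for this formulation.

\begin{thm}\label{continua}
Let $(X,f)$ be expansive, where $X$ is connected, locally connected and not a point. For each $r>0$ there is $\beta>0$ such that, for every $x\in X$, the component of $x$ in the subspace $W^s_r(x)$ of $X$ has diameter at least $\beta$.
\end{thm}

\subsection{Cohomology with compact supports}

Let $\F=\mathbb Z/2\mathbb Z$. In this subsection all spaces are locally compact and Hausdorff. We write $H_c^n(Y)$ for sheaf cohomology with compact supports and coefficients in $\F$, and $H^*_c(Y)=\bigoplus_nH^n_c(Y)$. Note that $H^0_c(Y)\neq0$ if and only if $Y$ has a nonempty compact open subset, and that $H^*_c$ takes topological disjoint unions to direct sums. We use the following standard properties (see \cite{Br} and \cite[Chapters II and III]{KS}).

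\begin{itemize}
\item[(H1)] For $C\subset Y$ closed and $U\subset Y$ open, there are functorial maps of {\it restriction} $H_c^*(Y)\to H_c^*(C)$ and {\it extension by zero} $H_c^*(U)\to H_c^*(Y)$. The composites $H_c^*(U)\to H_c^*(Y)\to H_c^*(C)$ and $H_c^*(U)\to H_c^*(U\cap C)\to H_c^*(C)$ agree. For a compact pair $(K,L)$, the group $H_c^*(K\setminus L)$ is the \v Cech group $\check H^*(K,L)$, and both kinds of maps are then induced by inclusions of pairs.
\item[(H2)] For increasing open sets $U_m$ and decreasing closed sets $C_m$,
\[H_c^*\Big(\bigcup U_m\Big)=\varinjlim H_c^*(U_m),\qquad H_c^*\Big(\bigcap C_m\Big)=\varinjlim H_c^*(C_m).\]
\item[(H3)] For a continuous map $\pi:Y\to Z$, the sheaf $R^n\pi_!\F$ has stalk $H^n_c(\pi^{-1}z)$ at $z$. The inclusion of an open set $U\subset Y$ induces a morphism $R^n(\pi|_U)_!\F\to R^n\pi_!\F$, which is extension by zero on each stalk. There is a Leray spectral sequence $H^i_c(Z;R^n\pi_!\F)\Rightarrow H_c^{i+n}(Y)$, whose edge map is restriction to the fibers.
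\item[(H4)] For a local homeomorphism $g:Y'\to Y$, the stalk of $g_!\F$ at $y$ has basis $g^{-1}(y)$, and $H^*_c(Y;g_!\F)=H^*_c(Y')$. Summation over the fibers induces a map $g_!:H_c^*(Y')\to H_c^*(Y)$. It is functorial, it commutes with restriction to a closed subset of $Y$ and its preimage, and it is extension by zero when $g$ is an open inclusion.
\item[(H5)] Let $\mathcal F$ be a sheaf on a compact metric space $Z$. Then $H^i(Z;\mathcal F)=0$ for $i>\dim Z$. If $\mathcal F$ is {\it soft}, that is, if sections over closed sets extend to $Z$, then $H^i(Z;\mathcal F)=0$ for all $i>0$.
\end{itemize}

Given $\pi:Y\to Z$ and $\xi\in H^n_c(Y)$, we call the restriction $\xi(z)\in H_c^n(\pi^{-1}z)$ the {\it value} of $\xi$ at $z$, and put $\supp\xi=\{z\in Z:\xi(z)\neq0\}$. Since values are germs of a section of $R^n\pi_!\F$, the set $\supp\xi$ is closed, and two classes with the same value at $z$ have the same values near $z$.

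\begin{prop}\label{leray}
Let $\pi:Y\to Z$ be continuous with $Z$ compact metric. Suppose that $H_c^*(\pi^{-1}z)=0$ for all $z$ outside a countable set $D$.
\begin{itemize}
\item[(i)] If $\xi\in H^n_c(Y)$ is nonzero, then $\supp\xi$ is nonempty, compact and countable.
\item[(ii)] Every element of $H^n_c(\pi^{-1}z)$ is the value at $z$ of a class in $H^n_c(Y)$.
\item[(iii)] Given $\xi$ and $z$, there are arbitrarily small balls $B$ about $z$ for which some class has the same values as $\xi$ on $B$ and the value $0$ outside $B$.
\end{itemize}
\end{prop}

\begin{proof}
A section of $R^n\pi_!\F$ over a nonempty closed set $C$ extends to a neighborhood of $C$. There are arbitrarily small $r>0$ such that no point of $D$ is at distance exactly $r$ from $C$. For such $r$, the extended section on $\{d(\cdot,C)\leq r\}$ and the zero section on $\{d(\cdot,C)\geq r\}$ glue to a global section. Hence the sheaves $R^n\pi_!\F$ are soft. By (H3) and (H5), $H^n_c(Y)$ is identified with the space of global sections of $R^n\pi_!\F$. This gives (i), and the gluing above gives (ii) and (iii).
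\end{proof}

For a set $I$ and an $\F$-vector space $G$, let $C_j(I;G)$ be the space of finitely supported functions $I^{j+1}\to G$, with the boundary operator induced by the sum of the $j+1$ deletions of a coordinate. If $q\in I$, then every cycle of degree $j\geq1$ is the boundary of the chain obtained by putting $q$ in front of each tuple. The same holds in degree $0$ when the sum of the coefficients is zero.

Let $p:Y\to X$ be a local homeomorphism. For $j\geq0$, let $Y_j\subset Y^{j+1}$ consist of the tuples whose entries have the same image under $p$. The projection $p_j:Y_j\to X$ and the deletions $\partial_0,\dots,\partial_j:Y_j\to Y_{j-1}$ are local homeomorphisms. With $\partial=\sum_i(\partial_i)_!$ we get, for each $n$, a complex
\begin{equation}\label{complex}
\cdots\xrightarrow{\ \partial\ }H^n_c(Y_2)\xrightarrow{\ \partial\ }H^n_c(Y_1)\xrightarrow{\ \partial\ }H^n_c(Y_0).
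\end{equation}
The next proposition uses a resolution familiar from the homology of \'etale groupoids (see \cite{CM}).

\begin{prop}\label{descent}
Let $X$ be a finite-dimensional compact metric space and let $p:Y\to X$ be a surjective local homeomorphism. If \eqref{complex} is exact at $H^n_c(Y_j)$ for all $n\geq0$ and $j\geq1$, then $p_!:H^n_c(Y)\to H^n_c(X)$ is onto for all $n$.
\end{prop}

\begin{proof}
Put $\mathcal F_j=(p_j)_!\F$. The complex of sheaves $\cdots\to\mathcal F_1\to\mathcal F_0\to\F\to0$ is exact, since its stalk at $x$ is the augmented complex $C_*(p^{-1}x;\F)$. So it splits into short exact sequences
\[0\to\mathcal K_{j+1}\to\mathcal F_j\to\mathcal K_j\to0\qquad(j\geq0),\]
where $\mathcal K_0=\F$. By (H4), $H^n(X;\mathcal F_j)=H^n_c(Y_j)$.

We show by descending induction on $n$ that $H^n(X;\mathcal F_j)\to H^n(X;\mathcal K_j)$ is onto for all $j\geq0$. For $n>\dim X$ this follows from (H5). Assume it for $n+1$, and let $\zeta\in H^{n+1}(X;\mathcal K_{j+1})$ have image zero in $H^{n+1}(X;\mathcal F_j)$. Lift $\zeta$ to $\xi\in H^{n+1}(X;\mathcal F_{j+1})$. Then $\partial\xi=0$, so $\xi$ is a boundary. As the composite $\mathcal F_{j+2}\to\mathcal F_{j+1}\to\mathcal K_{j+1}$ vanishes, $\zeta=0$. Therefore the connecting map $H^n(X;\mathcal K_j)\to H^{n+1}(X;\mathcal K_{j+1})$ is zero, which finishes the induction. The case $j=0$ is the assertion.
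\end{proof}

\subsection{Local contractibility}

Apart from local connectedness, the following well-known fact is all that we use about locally contractible spaces.

\begin{prop}\label{finite}
Let $X$ be a finite-dimensional, locally contractible, compact metric space. Let $(K,L)$ and $(K',L')$ be compact pairs in $X$ with $K\subset{\rm int}\,K'$ and $L\subset{\rm int}\,L'$. Then $\check H^*(K',L')\to\check H^*(K,L)$ has finite rank.
\end{prop}

\begin{proof}
Embed $X$ in a Euclidean space. By \cite[Theorem A.7]{Ha}, there is a retraction $\rho$ of a neighborhood of $X$ onto $X$. Take a cubical grid, and let $P$ and $Q$ be the unions of the closed cubes meeting $K$ and $L$ respectively. If the grid is fine enough, then $\rho$ maps $(P,Q)$ into $(K',L')$. So the inclusion $(K,L)\subset(K',L')$ factors through a pair of finite polyhedra.
\end{proof}

\subsection{Countable compact sets}

For a countable compact metric space $C$ and an ordinal $\gamma$, let $C^{(\gamma)}$ be the $\gamma$-th Cantor--Bendixson derivative. The {\it height} of $z$ in $C$ is the largest $\gamma$ with $z\in C^{(\gamma)}$. It depends only on a neighborhood of $z$ in $C$, and all other points near $z$ have smaller height. If $C\neq\emptyset$, then the height has a maximum, which is attained at finitely many points. For two such sets in a common metric space, $(C_1\cup C_2)^{(\gamma)}=C_1^{(\gamma)}\cup C_2^{(\gamma)}$.

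\section{Some auxiliary lemmas}\label{aux}

Here we define the linear maps mentioned in the introduction and use them to prove a closing lemma.
\medskip

In this section and the next, $(X,f)$ is an expansive system and $d,\lambda,\varepsilon$ are as in Theorem \ref{fathi}. Put $c=\varepsilon/10$, and choose $c'$ and $\eta$ with
\[c<c'<2c,\qquad 0<\eta<c,\qquad c'+\eta<\lambda c,\qquad 2\eta<(\lambda-1)c.\]
Choose $0<\delta<\eta$ such that $d(x,y)\leq\delta$ implies $d(f^{-1}x,f^{-1}y)\leq\eta$. A {\it pseudo orbit} will mean a finite or infinite sequence $(z_i)$ with $d(fz_i,z_{i+1})\leq\delta$ for all consecutive terms. Then $d(fz_i,z_{i+1})$ and $d(z_i,f^{-1}z_{i+1})$ are both at most $\eta$.

\begin{lem}\label{track}
\begin{itemize}
\item[(i)] If $(z_0,z_1,z_2)$ is a pseudo orbit, $d(y,z_0)\leq c'$ and $d(f^2y,z_2)\leq c'$, then $d(fy,z_1)<c$.
\item[(ii)] If $(z_i)_{i\geq0}$ and $(z'_i)_{i\geq0}$ are pseudo orbits with $z_0=z_0'$ and $s=\sup_id(z_i,z_i')\leq4c$, then $s<c$.
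\end{itemize}
\end{lem}

\begin{proof}
For the pair $fy,z_1$, the left side of \eqref{hyp} is at most $c'+\eta<\varepsilon$. Hence $\lambda d(fy,z_1)\leq c'+\eta<\lambda c$, which is (i). For the pair $z_i,z'_i$ with $i\geq1$, it is at most $s+2\eta<\varepsilon$, so $\lambda d(z_i,z_i')\leq s+2\eta$. This inequality is trivial for $i=0$. Thus $\lambda s\leq s+2\eta$, and (ii) follows.
\end{proof}

Take $0<\theta<\delta/2$ such that $d(x,y)<\theta$ implies $d(fx,fy)<\delta/2$. Fix a finite set $A\subset X$ such that every point is at distance less than $\theta$ from $A$. A {\it word} is a finite pseudo orbit in $A$. An {\it itinerary} of $x$ is a sequence $(a_i)_{i\geq0}$ in $A$ with $d(f^ix,a_i)<\theta$ for all $i$. Every point has an itinerary, and itineraries are pseudo orbits.

For a pseudo orbit $(a_i)$ in $A$ and indices $m<n$, consider the locally compact set
\[E[m,n]=\{y\in X: d(f^my,a_m)<c,\ \ d(f^iy,a_i)\leq c\ \text{ for }m<i\leq n\}.\]
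By Lemma \ref{track}(i), we also have
\[E[m,n]=\{y\in X: d(f^iy,a_i)<c\ \text{ for }m\leq i<n,\ \ d(f^ny,a_n)\leq c\}.\]
Write $(m,n)\leq(m',n')$ if $m\leq m'$ and $n\leq n'$. In this case $E[m,n']$ is closed in $E[m,n]$ by the first formula, and open in $E[m',n']$ by the second. Restriction followed by extension by zero gives a map
\begin{equation}\label{trans}
H_c^*(E[m,n])\longrightarrow H_c^*(E[m,n'])\longrightarrow H_c^*(E[m',n']).
\end{equation}
If also $(m',n')\leq(m'',n'')$, then the open subset $E[m,n']$ and the closed subset $E[m',n'']$ of $E[m',n']$ intersect in $E[m,n'']$. So by (H1) the maps \eqref{trans} form a direct system.

For a word $w=a_0\cdots a_n$ with $n\geq1$, put $E(w)=E[0,n]$. The homeomorphism $f^m$ identifies $E[m,n]$ with $E(a_m\cdots a_n)$. Hence \eqref{trans} for $(0,1)\leq(n-1,n)$ is a linear map
\[T(w):H_c^*(E(a_0a_1))\longrightarrow H_c^*(E(a_{n-1}a_n)),\]
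and
\begin{equation}\label{cocycle}
T(a_0\cdots a_n)=T(a_k\cdots a_n)\,T(a_0\cdots a_{k+1})\qquad(0\leq k<n).
\end{equation}
Since $T(w)$ factors through $H^*_c(E(w))$,
\begin{equation}\label{nonempty}
T(w)\neq0\quad\text{implies}\quad E(w)\neq\emptyset.
\end{equation}

These maps compute the cohomology of stable sets.

\begin{lem}\label{limit}
Let $(a_i)_{i\geq0}$ be an itinerary of $x$. Then $H_c^*(W^s(x))$ is the direct limit of the spaces $H_c^*(E(a_ka_{k+1}))$ under the maps $T(a_ka_{k+1}a_{k+2})$. In particular, if $W^s(x)$ is essential, then there is $k$ such that $T(a_k\cdots a_n)\neq0$ for all $n>k$.
\end{lem}

\begin{proof}
Put $W_m=\bigcap_{n>m}E[m,n]$. If $y\in W_m$, then $d_+(f^mx,f^my)\leq2c$, so $y\in W^s(x)$. For every $y\in W^s(x)$ we have $\limsup_id(f^iy,a_i)\leq\theta<c$. Using the second formula for $E[m,n]$, we conclude that
\[W_m=\{y\in X:\sup_{i\geq m}d(f^iy,a_i)<c\},\]
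and that the $W_m$ are increasing open subsets of $W^s(x)$ which cover it. By Proposition \ref{basic}(ii), $W_m$ gets the same topology from $W^s(x)$ as from $X$. Now (H1) and (H2) give
\[H_c^*(W^s(x))=\varinjlim_mH_c^*(W_m)=\varinjlim_m\varinjlim_nH_c^*(E[m,n]).\]
This is the limit of the system \eqref{trans}, in which the pairs $(k,k+1)$ are cofinal.
\end{proof}

\begin{lem}\label{rank}
If $X$ is locally contractible, then $T(w)$ has finite rank for every word $w$ with at least three letters.
\end{lem}

\begin{proof}
By \eqref{cocycle} we may assume that $w=a_0a_1a_2$. For $r,s\in\{c,c'\}$, put
\[K_s=\{y: d(f^2y,a_2)\leq s\},\qquad L_{r,s}=\{y\in K_s: d(y,a_0)\geq r\},\]
and $G_{r,s}=K_s\setminus L_{r,s}$. By Lemma \ref{track}(i), $d(fy,a_1)<c$ for $y\in G_{r,s}$. Consequently $G_{c,c}=E(w)$, the set $G_{c,c'}$ is closed in $E[0,1]$, and $G_{c',c}$ is open in $E[1,2]$. So $T(w)$ factors through the composite
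\[H_c^*(G_{c,c'})\longrightarrow H_c^*(G_{c,c})\longrightarrow H_c^*(G_{c',c}).\]
By (H1), this composite is induced by the inclusion $(K_c,L_{c',c})\subset(K_{c'},L_{c,c'})$. As $c<c'$, we have $K_c\subset{\rm int}\,K_{c'}$ and $L_{c',c}\subset{\rm int}\,L_{c,c'}$. The lemma follows from Theorem \ref{dim} and Proposition \ref{finite}.
\end{proof}

We say that $y$ {\it traces} a sequence $(b_i)_{i\in\mathbb Z}$ if $d(f^iy,b_i)\leq c$ for all $i$. By Proposition \ref{basic}(i), at most one point does so. The linear algebra in the following closing lemma is of the type used for cocyclic subshifts \cite{Kw} and in iteration lemmas for rational series \cite{Re}.

\begin{lem}\label{closing}
Suppose that $X$ is locally contractible and that $W^s(x)$ is essential. Let $(a_i)_{i\geq0}$ be an itinerary of $x$. Then there are $m\geq0$ and an infinite set $\mathcal N$ of integers greater than $m$ such that every two-sided infinite concatenation of the words
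\[u_n=a_m\cdots a_{n-1},\qquad n\in\mathcal N,\]
is traced by a point of $X$.
\end{lem}

\begin{proof}
Let $r(k)=\min_{n\geq k+2}\rank T(a_k\cdots a_n)$. By \eqref{cocycle}, this minimum is attained for all large $n$, and $r(k)\leq r(k+1)$. There are finitely many words of three letters, so $r(k)$ is bounded by Lemma \ref{rank}. Hence $r(k)$ equals a constant $r$ for large $k$, and $r\geq1$ by Lemma \ref{limit}.

Some word $ab$ of two letters occurs infinitely often in the itinerary. Choose positions $m_0<m_1<\cdots$ at which it begins, with $r(m_0)=r$ and $m_{j+1}\geq m_j+2$, so sparse that each endomorphism
\[M_j=T(a_{m_j}\cdots a_{m_{j+1}+1})\]
of $H^*_c(E(ab))$ has rank $r$. For $j\geq1$, let $I_j$ be the image of $M_{j-1}$. By \eqref{cocycle}, the rank of $M_jM_{j-1}$ is at least $r(m_{j-1})=r$. Thus $M_j$ maps $I_j$ isomorphically onto $I_{j+1}$.

Let $V$ be the sum of the images of the maps $T(eab)$, where $e\in A$ and $eab$ is a word. This space is finite-dimensional and contains every $I_j$. Let $v_j\in\bigwedge^rV$ generate the line $\bigwedge^rI_j$. The linear spans of the sets $\{v_j:j\geq l\}$ decrease with $l$, so there is $i\geq1$ such that they coincide for all $l\geq i$. Then $v_i$ belongs to all of these spans. Since $(\bigwedge^rM_i)v_i\neq0$, the set
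\[J=\{j>i:(\textstyle\bigwedge^rM_i)v_j\neq0\}\]
is infinite. For $j\in J$, the map $M_i$ is injective on $I_j$, and hence takes it isomorphically onto $I_{i+1}$.

Put $m=m_i$ and $\mathcal N=\{m_j:j\in J\}$. For $j,j'\in J$, the word $u_{m_{j'}}$ begins with $ab$, and
\[T(u_{m_{j'}}ab)=M_{j'-1}\cdots M_{i+1}M_i\]
maps $I_j$ isomorphically onto $I_{j'}$. By \eqref{cocycle}, we get $T(wab)\neq0$ for every finite concatenation $w$ of the words $u_n$ with $n\in\mathcal N$. So $E(wab)\neq\emptyset$ by \eqref{nonempty}. If $(b_t)_{t\in\mathbb Z}$ is a two-sided concatenation, it follows that the nested compact sets
\[\{y\in X: d(f^ty,b_t)\leq c\ \text{ for }|t|\leq l\},\qquad l\geq1,\]
are nonempty. A point of their intersection traces $(b_t)$.
\end{proof}

\section{Proof of Theorem \ref{essential}}

We would like to compute the cohomology of $X$ by regarding the stable sets as the fibers of a map. Since a stable set may be dense, this cannot be done on $X$ itself. We first construct a space $Y$, locally homeomorphic to $X$, on which it can be done.
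\medskip

Let $P\subset X^{\{0,1,2,\dots\}}$ be the compact space of all pseudo orbits $(z_i)_{i\geq0}$ with $z_0\in A$. We identify nearby sequences, as is usual in symbolic presentations of expansive systems (see \cite{Fr}). Write $z\sim z'$ if $z_0=z_0'$ and $d(z_i,z_i')\leq4c$ for all $i$. This relation is closed, and it is transitive by Lemma \ref{track}(ii). Hence $S=P/{\sim}$ is compact and metrizable.

A {\it prefix} is a finite pseudo orbit $u=(z_0,\dots,z_{m-1})$ with $m\geq1$ and $z_0\in A$; its other terms are arbitrary points of $X$. It determines an open set $V_u\subset X$ and a continuous map $s_u:V_u\to S$ by
\begin{gather*}
V_u=\{y\in X: d(fz_{m-1},f^my)<\delta\},\\
s_u(y)=[z_0,\dots,z_{m-1},f^my,f^{m+1}y,\dots].
\end{gather*}
The same formula defines $s_u$ continuously on the compact set where $d(fz_{m-1},f^my)\leq\delta$. On that set, Lemma \ref{track}(ii) gives
\begin{equation}\label{plaque}
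s_u(y)=s_u(y')\iff d_+(f^my,f^my')\leq4c\iff d_+(f^my,f^my')<c.
\end{equation}
If $y\in V_u$ and $n>m$, we may {\it prolong $u$ along $y$} to the prefix $v=(u,f^my,\dots,f^{n-1}y)$. Then
\begin{equation}\label{prolong}
V_v=\{y': d(f^ny,f^ny')<\delta\}\qquad\text{and}\qquad s_v(y)=s_u(y).
\end{equation}

For two prefixes $u,v$, the set $\{y\in V_u\cap V_v: s_u(y)=s_v(y)\}$ is open. Indeed, the two sequences involved agree beyond the lengths of $u$ and $v$. So they are equivalent exactly when their initial points coincide and finitely many distances are at most $4c$. By Lemma \ref{track}(ii), these inequalities may be replaced by strict ones.

Let $Y\subset X\times S$ be the union of the graphs of all the maps $s_u:V_u\to S$. By the last paragraph, the graphs of the restrictions of these maps to open sets form a base for a topology, and we give $Y$ this topology. Let $p:Y\to X$ and $\pi:Y\to S$ be the projections.

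\begin{lem}\label{unroll}
\begin{itemize}
\item[(i)] The space $Y$ is locally compact and Hausdorff, $\pi$ is continuous, and $p$ is a surjective local homeomorphism with countable fibers.
\item[(ii)] If $(y,q)\in Y$, then $p$ maps $\pi^{-1}(q)$ homeomorphically onto $W^s(y)$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By construction, $p$ is a local homeomorphism and $\pi$ is continuous. So $Y$ is locally compact, and it is Hausdorff because $(p,\pi)$ is injective. If $a\in A$ and $d(y,a)<\theta$, then $y\in V_{(a)}$; thus $p$ is onto. For each $m$, divide the prefixes of length $m$ into finitely many families, so that two members of one family have the same initial point and their corresponding terms are within $4c$ of each other. For a given $y$, each family produces at most one point $s_u(y)$. Hence $p^{-1}(y)$ is countable.

(ii) Write $q=s_u(y)$, where $u$ has length $m$. If $(y',q)\in Y$, then $d(f^iy,f^iy')\leq4c$ for all large $i$, so $y'\in W^s(y)$. Conversely, let $y'\in W^s(y)$. Choose $n>m$ with $d_+(f^ny,f^ny')<\delta$, and prolong $u$ along $y$ to a prefix $v$ of length $n$. By \eqref{plaque} and \eqref{prolong}, $y'\in V_v$ and $s_v(y')=q$. Thus $p:\pi^{-1}(q)\to W^s(y)$ is a bijection.

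The intersection of $\pi^{-1}(q)$ with the graph of $s_u$ is an open neighborhood of $(y,q)$ in $\pi^{-1}(q)$. By \eqref{plaque}, $p$ maps it homeomorphically onto the subspace
\[\{y'\in V_u: d_+(f^my,f^my')<c\}\]
of $X$. This set is open in $W^s(y)$, and its two topologies agree by Proposition \ref{basic}(ii). The same applies at every point of $\pi^{-1}(q)$. So the bijection is a local homeomorphism, and hence a homeomorphism.
\end{proof}

For a stable set $L$, let $S_L=\{q\in S:p(\pi^{-1}q)=L\}$. By Lemma \ref{unroll}, $S_L$ is nonempty and countable, and $p^{-1}(y)=\{y\}\times S_L$ for $y\in L$. Form the spaces $Y_j$ as in \eqref{complex}, and let $\pi_j:Y_j\to S^{j+1}$ be induced by $\pi$. The fiber of $\pi_j$ over $\bq=(q_0,\dots,q_j)$ is empty unless $\bq\in S_L^{j+1}$ for some $L$. In that case it is the diagonal of $L^{j+1}$, and we identify it with $L$. So a class $\xi\in H^n_c(Y_j)$ has values $\xi(\bq)\in H^n_c(L)$ for $\bq\in S_L^{j+1}$.

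\begin{lem}\label{sum}
Let $j\geq1$, $\xi\in H^n_c(Y_j)$ and $q_0,\dots,q_{j-1}\in S_L$. Then
\[(\partial\xi)(q_0,\dots,q_{j-1})=\sum_{i=0}^j\ \sum_{q\in S_L}\xi(q_0,\dots,q_{i-1},q,q_i,\dots,q_{j-1}),\]
and only finitely many terms are nonzero.
\end{lem}

\begin{proof}
Let $C$ be the fiber of $\pi_{j-1}$ over $(q_0,\dots,q_{j-1})$. The closed set $\partial_i^{-1}(C)$ is the disjoint union of the fibers of $\pi_j$ appearing in the inner sum. Each of them is the image of a continuous section of the local homeomorphism $\partial_i^{-1}(C)\to C$, so it is open in $\partial_i^{-1}(C)$. Therefore $H^n_c(\partial_i^{-1}C)=\bigoplus_{q\in S_L}H^n_c(L)$, and the formula follows from (H4).
\end{proof}

The next two lemmas are proved under the following assumption, which will lead to a contradiction.

\begin{ass}\label{assum}
At most countably many stable sets are essential.
\end{ass}

Under Assumption \ref{assum}, Proposition \ref{leray} applies to every $\pi_j$. Let $L$ be a stable set and $0\neq\alpha\in H^n_c(L)$. Choose $j\geq0$, a point $\bq\in S_L^{j+1}$ and a class $\xi\in H^n_c(Y_j)$ with $\xi(\bq)=\alpha$. Define $h(\alpha)$ to be the height of $\bq$ in $\supp\xi$. We put $h(0)=-1$, which is regarded as smaller than every ordinal.

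\begin{lem}\label{height}
The ordinal $h(\alpha)$ does not depend on $j$, $\bq$ or $\xi$. Moreover, $h(\alpha+\alpha')\leq\max\{h(\alpha),h(\alpha')\}$ for $\alpha,\alpha'\in H^n_c(L)$.
\end{lem}

\begin{proof}
For fixed $j$ and $\bq$, the value $\alpha$ determines $\supp\xi$ near $\bq$. We describe this set in terms which do not involve $j$ or $\bq$.

Fix $y\in L$ and write $q_i=s_{u_i}(y)$. For any sufficiently large $m$, we may prolong all the $u_i$ along $y$ to length $m$. By \eqref{prolong}, the sets $V_{u_i}$ are then all equal to
\[V=\{y': d(f^my,f^my')<\delta\}.\]
The map $\sigma=(s_{u_0},\dots,s_{u_j})$ is continuous on the compact set $\widehat V=\{y': d(f^my,f^my')\leq\delta\}$. By \eqref{plaque}, it identifies $y'$ and $y''$ exactly when $d_+(f^my',f^my'')\leq4c$. Let $Q$ be the quotient of $\widehat V$ by this relation, and let $\kappa:V\to Q$ be the restriction of the quotient map. Then $\sigma|_V=\iota\circ\kappa$, where $\iota:Q\to S^{j+1}$ is a closed embedding. Each nonempty fiber of $\kappa$ is an open subset of a stable set.

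The class $\alpha$ is the extension by zero of a class on a relatively compact open subset of $L$. By Proposition \ref{basic}(iii), this subset lies in $\kappa^{-1}(\kappa y)$ if $m$ is large. So $\alpha$ is the extension by zero of some $\alpha_0\in H^n_c(\kappa^{-1}(\kappa y))$. By (H3), $\alpha_0$ is the germ of a section $\tau$ of $R^n\kappa_!\F$ over a neighborhood $U$ of $\kappa y$. Let $C$ be the set of $t\in U$ such that $\kappa^{-1}(t)\neq\emptyset$ and the extension by zero of $\tau(t)$ to the stable set containing $\kappa^{-1}(t)$ is nonzero.

The graph of $\sigma|_V$ is open in $Y_j$. By (H3), it gives a morphism
\[\iota_*R^n\kappa_!\F=R^n(\sigma|_V)_!\F\longrightarrow R^n(\pi_j)_!\F,\]
which on each stalk is extension by zero from a fiber of $\kappa$ to its stable set. The image of $\tau$ is a local section with germ $\alpha$ at $\bq$ and with support $\iota(C)$. Hence $\supp\xi$ coincides with $\iota(C)$ near $\bq$. Thus a neighborhood of $\bq$ in $\supp\xi$ is homeomorphic to a neighborhood of $\kappa y$ in $C$, with $\bq$ corresponding to $\kappa y$.

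Given two choices of $(j,\bq)$, we can use the same $y$, $m$, $\alpha_0$ and $\tau$ for both. They yield the same set $C$, and so the same height. The last assertion follows from the inclusion $\supp(\xi+\xi')\subset\supp\xi\cup\supp\xi'$.
\end{proof}

\begin{lem}\label{exact}
The complex \eqref{complex} is exact at $H^n_c(Y_j)$ for all $n\geq0$ and $j\geq1$.
\end{lem}

\begin{proof}
Let $\xi\in H^n_c(Y_j)$ be a nonzero cycle. By Proposition \ref{leray}(i), the function $\bq\mapsto h(\xi(\bq))$ has a maximum $\gamma\geq0$, attained on a finite set $D$. It is enough to find a boundary whose difference from $\xi$ has only values with $h<\gamma$. Indeed, a decreasing sequence of ordinals is finite, so after finitely many such steps all values vanish, and then the class is zero.

By Lemma \ref{height}, for each stable set $L$ we can form the vector space
\[G_L=\{\alpha\in H^n_c(L):h(\alpha)\leq\gamma\}\big/\{\alpha\in H^n_c(L):h(\alpha)<\gamma\}.\]
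If all values of a class $\zeta\in H^n_c(Y_l)$ satisfy $h\leq\gamma$, then $h(\zeta(\bq))=\gamma$ for only finitely many $\bq$. So the values of $\zeta$ define a chain
\[\bar\zeta\in\bigoplus_LC_l(S_L;G_L).\]
By Lemmas \ref{sum} and \ref{height}, for $l\geq1$ the values of $\partial\zeta$ also satisfy $h\leq\gamma$, and $\overline{\partial\zeta}=\partial\bar\zeta$. In particular, $\bar\xi$ is a cycle, supported on $D$.

Fix a point $q_L\in S_L$ for each $L$. For $\bq\in D\cap S_L^{j+1}$, Proposition \ref{leray}(ii) gives $\zeta_{\bq}\in H^n_c(Y_{j+1})$ with value $\xi(\bq)$ at $(q_L,\bq)$. By Lemma \ref{height}, this point has height $\gamma$ in $\supp\zeta_\bq$, so the other points of the support near it have smaller height. By Proposition \ref{leray}(iii), we may arrange that all the other values of $\zeta_\bq$ satisfy $h<\gamma$.

Put $\zeta=\sum_{\bq\in D}\zeta_\bq$. Then $\bar\zeta$ is obtained from $\bar\xi$ by putting the appropriate $q_L$ in front of each tuple. Since $\bar\xi$ is a cycle of degree $j\geq1$, we get $\partial\bar\zeta=\bar\xi$. This says that all values of $\xi-\partial\zeta$ satisfy $h<\gamma$, as required.
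\end{proof}

\begin{proof}[Proof of Theorem \ref{essential}]
Suppose that Assumption \ref{assum} holds. By Theorem \ref{dim}, Lemma \ref{exact} and Proposition \ref{descent}, the map $p_!:H^0_c(Y)\to H^0_c(X)$ is onto. As $X$ is compact and nonempty, $H^0_c(X)\neq0$. Hence $Y$ has a nonempty compact open subset. Intersecting it with a fiber of $\pi$ and using Lemma \ref{unroll}(ii), we obtain a nonempty compact open subset of a stable set. This contradicts the hypothesis.
\end{proof}

\section{Proof of Theorem \ref{mainthm} and Corollary \ref{omega}}

It remains to combine Theorem \ref{essential} with the closing lemma. In the situation of Lemma \ref{closing}, for $n\in\mathcal N$ we denote by $x_n$ the point tracing the periodic sequence $\cdots u_nu_nu_n\cdots$, in which a copy of $u_n$ starts at time $0$. By uniqueness of the tracing point, $f^{n-m}x_n=x_n$. Moreover,
\begin{equation}\label{follow}
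d(f^ix_n,f^{m+i}x)\leq2c\qquad(0\leq i<n-m).
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The space $X$ is locally connected, so it has finitely many components and they are open. One of them is infinite, and it is invariant under a power of $f$. Powers of $f$ are expansive. So we may assume that $X$ is connected and not a point. We use the notation of Section \ref{aux}.

We first check the hypothesis of Theorem \ref{essential}. Suppose that $K$ is a compact open subset of a stable set and $y\in K$. Let $C_n$ be the component of $f^ny$ in the subspace $W^s_c(f^ny)$ of $X$. By Proposition \ref{basic}, $C_n$ is a connected subset of $W^s(f^ny)$, and $f^n(K)$ is open and closed there. Hence $C_n\subset f^n(K)$. The diameter of $f^n(K)$ tends to zero by Proposition \ref{basic}(iii), and this contradicts Theorem \ref{continua}.

Thus uncountably many stable sets are essential. By Proposition \ref{basic}(iv), there is an essential stable set $W^s(x)$ which contains no periodic point. Apply Lemma \ref{closing} to $x$. If the periodic points $x_n$, $n\in\mathcal N$, were all equal to one point $z$, then \eqref{follow} would give $d_+(z,f^mx)\leq2c$, and so $f^{-m}z\in W^s(x)$. Therefore $x_n\neq x_{n'}$ for some $n,n'\in\mathcal N$.

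Put $N=(n-m)(n'-m)$. Let $w_0$ and $w_1$ be the words of length $N$ obtained by repeating $u_n$ and $u_{n'}$ respectively. The distinct points $x_n$ and $x_{n'}$ are fixed by $f^N$. By Proposition \ref{basic}(i), there is $0\leq t<N$ with $d(f^tx_n,f^tx_{n'})>4c$. Hence the letters of $w_0$ and $w_1$ in position $t$ are more than $2c$ apart.

For $e\in\{0,1\}^{\mathbb Z}$, let $\varphi(e)$ be the point tracing the concatenation in which $w_{e_k}$ starts at time $kN$ for every $k$. It exists by Lemma \ref{closing}. The graph of $\varphi$ is closed, so $\varphi$ is continuous. By uniqueness of tracing points, $\varphi$ intertwines the shift with $f^N$. If $e_k\neq e'_k$, then $f^{kN+t}\varphi(e)$ and $f^{kN+t}\varphi(e')$ are within $c$ of two points which are more than $2c$ apart. So $\varphi$ is injective, and $\Lambda=\varphi(\{0,1\}^{\mathbb Z})$ is the required set.
\end{proof}

In particular, $f^{kN}$ has at least $2^k$ fixed points, which gives Corollary \ref{growth}.

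\begin{proof}[Proof of Corollary \ref{omega}]
Apply Lemma \ref{closing} to $x$. Given $k\geq0$, choose $n\in\mathcal N$ with $n-m>2k$. By \eqref{follow} and Proposition \ref{basic}(i),
\[d(f^kx_n,f^{m+k}x)\leq2c\lambda^{-k}.\]
So the distance from $f^{m+k}x$ to the set of periodic points tends to zero, and the assertion about the $\omega$-limit set follows. Finally, a nonempty $l$-manifold without boundary has $H^l_c\neq0$ with coefficients in $\F$, so such a stable set is essential.
\end{proof}

\section{A path connected expansive system without periodic points}

We end with an elementary example showing that some local hypothesis is needed in Theorem \ref{mainthm}, even for path connected spaces.
\medskip

Let $g$ be a hyperbolic automorphism of $\mathbb T^2$. Some power $g^N$ has a subsystem conjugate to the full shift on two symbols, and hence a subsystem $\Omega_0$ conjugate to a Sturmian subshift. The set $\Omega=\bigcup_{i=0}^{N-1}g^i(\Omega_0)$ is compact and $g$-invariant, and it contains no periodic point. Put
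\[X=(\Omega\times\mathbb T^2)\cup(\mathbb T^2\times\Omega),\qquad f=(g\times g)|_X.\]
Then $(X,f)$ is expansive, being a subsystem of $g\times g$.

\medskip
\noindent{\bf Claim.} The space $X$ is path connected, and $f$ has no periodic point.

\begin{proof}
The space $X$ is the union of the tori $\{z\}\times\mathbb T^2$ and $\mathbb T^2\times\{z\}$ with $z\in\Omega$. Each torus of the first kind meets each torus of the second kind, so $X$ is path connected. A periodic point of $f$ would have a coordinate which lies in $\Omega$ and is periodic under $g$, and there is no such point.
\end{proof}

Every point of this space lies on an entire stable line of one of the tori, so Theorem \ref{essential} still provides essential stable sets. What fails is the finite rank statement of Lemma \ref{rank}. We do not know whether Theorem \ref{mainthm} remains true for spaces that are only assumed to be locally connected.

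\end{document}
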